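\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qbar}{\bar{\mathbb{Q}}}
\newcommand{\cN}{{\mathcal N}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}
\title{Torsion on Curves of Bounded Gonality and\\ Ideal Class Groups in Bounded Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every $\epsilon>0$ there is a fixed $n$ such that every positive integer $m$ is the order of a rational point on the Jacobian of an $n$-gonal curve over $\Q$ of genus $O(m^\epsilon)$. By specializing these curves, we find for every $m$ a number field $K$ of bounded degree with an ideal class of order $m$ and $\log|d_K|=O(m^\epsilon)$. Both results hold with $(\Z/m\Z)^r$ in place of $\Z/m\Z$. For prime $m$, the earlier constructions stop at the exponent $\frac12$. We also construct hyperelliptic Jacobians over $\Q$ whose rational torsion has arbitrarily large $4$-rank, which settles one case of a question of Gillibert and Levin.
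\end{abstract}

\section{Introduction}
This paper is concerned with how small a curve of bounded gonality, or a number field of bounded degree, can be if its class group is to have prescribed $m$-rank\footnote{The $m$-rank $\rk_mA$ of a finite abelian group $A$ is the largest $r$ for which $(\Z/m\Z)^r$ embeds in $A$. Curves are nonsingular, projective and geometrically irreducible. Following \cite{Lev}, we call a curve over $\Q$ $n$-gonal if it has a map of degree $n$ to $\mathbb{P}^1$; our maps are all defined over $\Q$.}. Levin \cite{Lev} showed that rational torsion on the Jacobian of an $n$-gonal curve specializes to ideal classes in number fields of degree $n$, and that many classical constructions of ideal classes arise in this way. In those constructions the genus grows linearly with $m$. Flynn and Lepr\'evost found hyperelliptic curves with torsion points whose order is quadratic in the genus, and later work has improved only the constant. We show that every exponent is attained, by every $m$, on curves whose gonality does not depend on $m$.

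\begin{theorem}\label{thcurves}
Let $0<\epsilon\le 1$ and $r\geq 1$. There is an integer $n=n(\epsilon,r)$ such that for every integer $m>1$ there exists an $n$-gonal curve $C$ over $\Q$, of genus $g$, with
\begin{equation*}
\rk_m\Jac(C)(\Q)_{\rm tors}\geq r,\qquad g\ll_{\epsilon,r} m^{\epsilon}.
\end{equation*}
One may take $n(\epsilon,1)\ll\epsilon^{-4}\log(2/\epsilon)$.
\end{theorem}

In particular, for every $A$ there is an $n$ such that, for large $g$, all primes up to $g^A$ are torsion primes for $n$-gonal curves of genus at most $g$. The arithmetic counterpart is as follows, where $d_K$ is the discriminant of $K$.

\begin{theorem}\label{thfields}
Let $0<\epsilon\le 1$ and $r\geq 1$. There is an integer $n=n'(\epsilon,r)$ such that for every integer $m>1$ there exists a CM field $K$ of degree at most $n$ with
\begin{equation*}
\rk_m\Cl(K)\geq r,\qquad \log|d_K|\ll_{\epsilon,r} m^{\epsilon}.
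\end{equation*}
\end{theorem}

Both theorems come from one explicit family of $2k$-gonal curves,
\begin{equation}\label{intro}
d\,(t^b+t^{-b})\prod_{j=1}^k(z-jt^{a_j})(z-jt^{-a_j})=z^k .
\end{equation}
The factors on the left are units on the part of the curve lying in $\mathbb{G}_m^2$, as in the fields of Ankeny, Brauer and Chowla \cite{ABC}. Their divisors give $k$ relations among $k$ divisors at infinity, and hence a finite subgroup of the Jacobian. The orders of its elements are governed by the numerator of a sum of about $k$ unit fractions, whose denominators are comparable to the genus and can be varied independently. Erd\H{o}s and Graham asked whether every residue modulo a prime $m$ is a sum of boundedly many reciprocals of integers up to $m^\epsilon$. Shparlinski \cite{Shp} showed that it is, and a version of his theorem lets us make our numerator divisible by $m$ while $k$ stays fixed.

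The specialization theorem of \cite{Lev} subtracts the unit rank from the $m$-rank, which here would leave nothing. We avoid this loss by choosing $t$ on the unit circle in such a way that $z$ is totally real. We also replace Hilbert's Irreducibility Theorem by congruences at auxiliary primes, in the manner of Yamamoto \cite{Yam}, so as to control the dependence on $m$.

The central problem in this subject is whether $\rk_m\Cl(K)$ is unbounded in every fixed degree. We do not solve it, since our $n$ grows with $r$. For the same reason, the two questions in \cite[\S1]{Lev}, on $p$-ranks for $n$-gonal curves with $p\nmid n$, are not answered here. Gillibert and Levin \cite[\S1.3]{GL} ask the hyperelliptic question for every $m>1$, and record only the case $m=2$ as known. By a separate short argument we settle the case $m=4$.

\begin{theorem}\label{thfour}
For every $r$ there is a hyperelliptic curve $C$ over $\Q$ with a rational Weierstrass point and $\rk_4\Jac(C)(\Q)_{\rm tors}\geq r$.
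\end{theorem}

Theorem \ref{thcurves} leaves open whether the gonality has to grow as $\epsilon\to0$.

\begin{question}
Let $n$ be fixed. Is the order of a rational torsion point on the Jacobian of an $n$-gonal curve over $\Q$ bounded by a polynomial in the genus?
\end{question}

\section{Overview of Previous Results}
Table \ref{table1} lists some of the known results on torsion points of large order in growing genus; see \cite{SS} for further references. When $m$ is a product of boundedly many small coprime factors, Theorem \ref{thcurves} follows from these results by taking fibre products. Its content lies in the remaining cases, above all when $m$ is prime. The cuspidal groups of modular curves can have very large order, but they give no comparable bound for a prescribed prime, and the gonality of modular curves tends to infinity \cite{Abr}.

\begin{table}[ht]
\centering
\caption{Orders $m$ of rational torsion points on Jacobians of $n$-gonal curves of genus at most $g$.}\label{table1}
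\medskip
\begin{tabular}{|l|c|c|}
\hline
Source & $n$ & $m$\\
\hline
Flynn \cite{Fly} & $2$ & $g^2+2g+1\le m\le g^2+3g+1$, $g$ even\\
\hline
Lepr\'evost \cite{Lep1} & $2$ & $2g^2+2g+1$, $2g^2+3g+1$\\
\hline
Lepr\'evost \cite{Lep2} & $2$ & all $m\le 3g$\\
\hline
Sadek, Suluyer \cite{SS} & $2$ & $4g^2+2g-2$, $4g^2+2g-4$\\
\hline
Theorem \ref{thcurves} & $n(A)$ & all $m\le g^A$, $g$ large\\
\hline
\end{tabular}
\end{table}

On the arithmetic side, Nagell \cite{Nag} found imaginary quadratic fields with a class of any given order $m$, and Yamamoto \cite{Yam} obtained $m$-rank $2$. Azuhata and Ichimura \cite{AI} obtained $m$-rank $r_2$ for fields of any signature $(r_1,r_2)$, and Nakano \cite{Nak} improved this to $r_2+1$. These and later results are surveyed in \cite{GL}. The defining polynomials of these fields involve $m$-th powers, so the resulting bounds on the discriminant are at least exponential in $m$. Specializing the hyperelliptic curves in Table \ref{table1} at integers suggests $\log|d_K|$ of size about $\sqrt m$. We know of no published result with a smaller exponent for general $m$. The counting results, such as \cite{Sou} and those in \cite{Lev}, treat $m$ as fixed. One expects imaginary quadratic fields with $|d_K|$ polynomial in $m$ to suffice, so Theorem \ref{thfields} is presumably still far from the truth.

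\section{Sums of Reciprocals}
Our analytic tool is the following variant of Shparlinski's theorem \cite{Shp}. We need arbitrary moduli and denominators in prescribed intervals, so we give a complete proof. The bilinear estimate in it is due to Karatsuba \cite{Kar}; see also \cite{BG}. We write $\bar x$ for the inverse of $x$ modulo $N$, and $e(y)=e^{2\pi\sqrt{-1}\,y}$.

\begin{theorem}\label{threcip}
Let $0<\epsilon\le1$. There is an even positive integer $s\ll\epsilon^{-4}\log(2/\epsilon)$ with the following property. Let $0<\delta\le1$, let $N\geq N_0(\epsilon,\delta)$, let $X_1,\ldots,X_s\geq N^\epsilon$, and let $\lambda$ be an even integer. Then there are integers $x_j\in[X_j,(1+\delta)X_j]$, prime to $N$, such that
\begin{equation*}
\bar x_1+\cdots+\bar x_s\equiv\lambda\pmod N.
\end{equation*}
\end{theorem}

\begin{proof}
We choose the $x_j$ independently at random among the integers prime to $N$ in the given intervals, with distributions to be specified. For $q\mid N$ and $(c,q)=1$, let $S_j(c/q)$ be the expected value of $e(c\bar x_j/q)$. The probability that the congruence holds is
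\begin{equation*}
\frac1N\sum_{q\mid N}\ \sum_{c\in(\Z/q\Z)^*}e(-c\lambda/q)\prod_{j=1}^sS_j(c/q).
\end{equation*}
The term $q=1$ contributes $1$ to the sum. If $N$ is even then so does the term $q=2$, because $s$ and $\lambda$ are even. Since $\sum_{q\geq3}q^{-2}<1$, it suffices to arrange that
\begin{equation}\label{goal}
\prod_{j=1}^s|S_j(c/q)|\le q^{-3}\qquad(q\mid N,\ q\geq3).
\end{equation}
Throughout, $N$ is large in terms of $\epsilon$ and $\delta$.

\emph{Small $q$.} Twelve of the $x_j$ are chosen uniformly. By inclusion and exclusion, the number of integers in $[X_j,(1+\delta)X_j]$ that are prime to $N$ and lie in a given reduced class modulo $q$ is
\begin{equation*}
\frac{\delta X_j\,\varphi(N)}{N\varphi(q)}+O(2^{\omega(N)}).
\end{equation*}
For $3\le q\le N^{\epsilon/2}$ it follows that $|S_j(c/q)|\le\varphi(q)^{-1}+N^{-\epsilon/3}$. As $\varphi(q)\geq q^{1/3}$ for $q\geq3$, this is at most $(1+N^{-\epsilon/6})q^{-1/3}\le q^{-1/4}$. This proves \eqref{goal} for such $q$.

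\emph{Large $q$.} Let $u=\lceil3/\epsilon\rceil$. There is a set $\mathcal Y\subset(0,\epsilon/3]$ of $O(u\log(2/\epsilon))$ numbers, forming a geometric progression, such that the intervals $[(2u-\frac23)y,(2u-\frac13)y]$, $y\in\mathcal Y$, cover $[\epsilon/2,1]$. To each $y\in\mathcal Y$ we assign $48u^3$ further indices $j$. Thus $s=12+48u^3\#\mathcal Y$.

Let $j$ be assigned to $y$, and put $Y=N^y$. Let $\mathcal P$ be the set of primes in $[Y,(1+\frac\delta4)Y]$ not dividing $N$, and let $P=\#\mathcal P=Y^{1-o(1)}$. Since $X_j/Y^2\geq N^{\epsilon/3}$, we can fix a prime $p_0\nmid N$ in $[X_j/Y^2,(1+\frac\delta4)X_j/Y^2]$. We take $x_j=p_0pp'$, with $p,p'$ independent and uniform in $\mathcal P$.

Suppose that $N^{\epsilon/2}<q\le N$, and choose $y\in\mathcal Y$ with $Y^{2u-2/3}\le q\le Y^{2u-1/3}$. For $\mu\in\Z/q\Z$, let $\nu(\mu)$ be the number of $u$-tuples in $\mathcal P$ with $\bar p_1+\cdots+\bar p_u\equiv\mu\pmod q$. If two tuples give the same $\mu$, then clearing denominators in $\sum1/p_i-\sum1/p_i'$ gives a multiple of $q$ of absolute value at most $u(2Y)^{2u-1}<q$. So the two sums of reciprocals are equal. As the primes exceed $u$, the tuples agree up to order. Hence $\nu(\mu)\le u!$.

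For $j$ assigned to $y$ we have $S_j(c/q)=P^{-2}T$, where $T=\sum_{p,p'}e(c'\bar p\bar p'/q)$ and $(c',q)=1$. By H\"older's inequality there are complex numbers $\theta_p$ of absolute value $1$ such that
\begin{equation*}
|T|^u\le P^{u-1}\sum_p\Big|\sum_{p'}e(c'\bar p\bar p'/q)\Big|^u\le P^{u-1}\sum_\mu\nu(\mu)|V(\mu)|,
\end{equation*}
where $V(\mu)=\sum_p\theta_p\,e(c'\bar p\mu/q)$. By orthogonality, $\sum_\mu|V(\mu)|^{2u}\le q\sum_\mu\nu(\mu)^2\le q\,u!P^u$. Using $\sum_\mu\nu(\mu)=P^u$ and H\"older's inequality again,
\begin{equation*}
\Big(\sum_\mu\nu(\mu)|V(\mu)|\Big)^{2u}\le P^{u(2u-1)}\sum_\mu\nu(\mu)|V(\mu)|^{2u}\le u!^2qP^{2u^2}.
\end{equation*}
Therefore
\begin{equation*}
|S_j(c/q)|^{2u^2}\le u!^2qP^{-2u}\le Y^{-1/4}\le q^{-1/(8u)}.
\end{equation*}
So $|S_j(c/q)|\le q^{-1/(16u^3)}$ for $48u^3$ indices $j$, and \eqref{goal} follows.
\end{proof}

\section{Theorems and Proofs}
We first fix notation. Let $k\geq2$, and let $b$ and $a_1<\cdots<a_k$ be positive integers. Put
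\begin{equation*}
F(z,t)=(t^b+t^{-b})\prod_{j=1}^k\frac{(z-jt^{a_j})(zt^{a_j}-j)}{zt^{a_j}},\qquad
\gamma_j=\frac{z-jt^{a_j}}{zt^{a_j}-j}.
\end{equation*}
Equation \eqref{intro} is then $dF(z,t)=1$. For $w\in\Z^k$ we write $\gamma^w=\prod_j\gamma_j^{w_j}$. For $x\geq0$ let
\begin{equation*}
h(x)=b+\sum_{i=1}^k\max(x,a_i),\qquad h_j=h(a_j).
\end{equation*}
In particular $h_1=b+\sum_ia_i$. Finally, let
\begin{equation*}
M=\big(\min(a_i,a_j)\big)_{i,j}+\operatorname{diag}(h_1,\ldots,h_k),\qquad G=M^{-1}\Z^k/\Z^k.
\end{equation*}
The matrix $M$ is symmetric and positive definite, so $G$ is a finite group of order $\det M$.

\begin{theorem}\label{thmain}
For all but finitely many $d\in\Q$, the equation $dF(z,t)=1$ defines a geometrically integral subscheme of $\mathbb{G}_m^2$, and its nonsingular projective model $C_d$ has the following properties. The function $t$ has degree $2k$, the genus is less than $4kh_1$, and $G$ embeds in $\Jac(C_d)(\Q)$.
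\end{theorem}

We begin with a computation of valuations, which will serve for number fields as well.

\begin{lemma}\label{lval}
Let $v$ be a $\Z$-valued valuation on a field of characteristic zero, and let $d,z,t$ be nonzero elements with $dF(z,t)=1$ and $v(d)=v(k!)=0$. Then the vector $(v(\gamma_1),\ldots,v(\gamma_k))$ is an integer multiple of a column of $M$.
\end{lemma}

\begin{proof}
Let $\sigma=v(z)$ and $\tau=v(t)$. Write
\begin{equation*}
v(z-jt^{a_j})=\min(\sigma,a_j\tau)+\delta_j^+,\qquad v(zt^{a_j}-j)=\min(\sigma+a_j\tau,0)+\delta_j^-.
\end{equation*}
Then $\delta_j^\pm\geq0$, and $\delta_j^\pm=0$ unless $\sigma=\pm a_j\tau$. Subtracting gives
\begin{equation}\label{vgamma}
v(\gamma_j)=\operatorname{sgn}(\sigma\tau)\min(|\sigma|,a_j|\tau|)+\delta_j^+-\delta_j^-,
\end{equation}
while the equation $v(F)=0$ reads
\begin{equation}\label{vF}
v(t^b+t^{-b})+\sum_j(\delta_j^++\delta_j^-)=\sum_j\max(|\sigma|,a_j|\tau|).
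\end{equation}

Suppose that $\tau=0$. If $\sigma\neq0$ then every $\delta_j^\pm$ vanishes. If $\sigma=0$ the same is true, because the terms on the left of \eqref{vF} are nonnegative with sum $0$. In either case every $v(\gamma_j)$ is $0$.

Suppose that $\tau\neq0$. Then $v(t^b+t^{-b})=-b|\tau|$, and \eqref{vF} shows that the sum of the $\delta_j^\pm$ is $|\tau|h(|\sigma/\tau|)>0$. So $\sigma=\pm a_j\tau$ for a unique $j$ and a unique sign. The corresponding $\delta_j^\pm$ equals $|\tau|h_j$, and the others vanish. By \eqref{vgamma}, $v(\gamma_i)=\pm|\tau|M_{ij}$ for all $i$, with this same sign.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmain}]
First let $d$ be an indeterminate and let $L_0=\Qbar(d)$. Over $L_0$ the scheme $dF=1$ is integral, with function field $L=\Qbar(z,t)$, in which $d=1/F$. After the substitution $z=t^{a_1}y$, the function $t^{h_1}(dF-1)$ lies in $L_0[y,y^{-1},t]$ and reduces modulo $t$ to $(-1)^kk!\,d\,(y-1)/y$. By Hensel's lemma $L$ embeds in $L_0((t))$ over $L_0$. So $L_0$ is algebraically closed in $L$, and the scheme is geometrically integral.

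Let $p$ be a prime and let $w\in\Z^k\setminus p\Z^k$. We claim that $\gamma^w$ is not a $p$-th power in $L\bar L_0$. If it were, Kummer theory would give $\gamma^w=f(F)u^p$ with $u\in L$ and $f$ a rational function over $\Qbar$. Let $c$ be the order of $f$ at $0$. Along a component of $t^{2b}+1=0$, the functions $F$ and $\gamma^w$ have orders $1$ and $0$, so $p\mid c$. Along $z=jt^{a_j}$ they have orders $1$ and $w_j$, so $w_j\equiv c\equiv0\pmod p$ for every $j$. This contradiction proves the claim.

Thus the cover obtained by extracting a $p$-th root of the unit $\gamma^w$ is also geometrically integral. This property passes from the generic fibre to all but finitely many fibres \cite[9.7.7]{EGA}. We apply it to the finitely many pairs $(p,w\bmod p)$ with $p\mid\det M$. For all but finitely many $d\in\Q$ we obtain a curve $C_d$ on which none of these $\gamma^w$ is a $p$-th power over $\Qbar$. The equation of $C_d$ has bidegree $(2k,2h_1)$ in $(z,t)$. So $\deg t=2k$, and the genus is at most $(2k-1)(2h_1-1)$.

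Write $(\gamma_j)$ for the divisor of $\gamma_j$. By Lemma \ref{lval}, for $\xi\in M^{-1}\Z^k$ the divisor $\sum_j\xi_j(\gamma_j)$ has integer coefficients. It is rational, has degree zero, and is principal if $\xi\in\Z^k$. This defines a homomorphism $G\to\Jac(C_d)(\Q)$. If an element $w/p$ of prime order $p$ lay in its kernel, then $\gamma^w$ would be a constant times a $p$-th power. So the homomorphism is injective.
\end{proof}

Next we exhibit an element of $G$ whose order we can control.

\begin{lemma}\label{lrho}
The group $G$ has an element whose order is divisible by the numerator of the positive rational number
\begin{equation*}
\rho=\frac k{a_1}\bigg(a_1+h_1-h_1^2\sum_{j=2}^k\frac1{j(j-1)h_j}\bigg).
\end{equation*}
\end{lemma}

\begin{proof}
Let $\phi(x)=\int_0^xh(y)^{-2}\,dy$ and $R=\lim_{x\to\infty}\phi(x)>0$. The function $h$ is constant on $[0,a_1]$, has slope $j$ on $[a_j,a_{j+1}]$, and has slope $k$ on $[a_k,\infty)$. Hence
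\begin{equation*}
R=\frac{a_1}{h_1^2}+\sum_{j=1}^{k-1}\frac1j\Big(\frac1{h_j}-\frac1{h_{j+1}}\Big)+\frac1{kh_k}=\frac{a_1\rho}{kh_1^2}.
\end{equation*}
Where $h$ is linear we have $(h\phi)'=h'\phi+1/h$ and $(h\phi)''=0$. So $h\phi$ is a continuous piecewise linear function vanishing at $0$. Its slope jumps by $\phi(a_i)$ at $a_i$, and its last slope is $kR$. Therefore
\begin{equation*}
h(x)\phi(x)=kRx-\sum_{i=1}^k\phi(a_i)\min(x,a_i).
\end{equation*}
Taking $x=a_j$ shows that the vector with coordinates $\xi_i=\phi(a_i)/(kR)$ satisfies $M\xi=(a_1,\ldots,a_k)$. So $\xi$ defines an element of $G$, and $\xi_1=a_1/(kRh_1^2)=1/\rho$.
\end{proof}

\begin{lemma}\label{lparam}
Let $0<\epsilon\le1$. There is an integer $k\ll\epsilon^{-4}\log(2/\epsilon)$ such that, for every $N$ sufficiently large in terms of $\epsilon$, one can choose $b,a_1,\ldots,a_k$ so that $h_1\ll_\epsilon N^\epsilon$ and $G$ has an element of order $N$.
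\end{lemma}

\begin{proof}
Let $k=s+1$, with $s$ as in Theorem \ref{threcip}, and put $D=k!^2$ and $\delta=1/(8k^2)$. Let $x_1$ be an odd prime in $[N^\epsilon,2N^\epsilon]$ not dividing $N$. For $2\le j\le k$ let $X_j=j(j-1)(1+3j\delta)x_1$. By Theorem \ref{threcip} there are integers $x_j\in[X_j,(1+\delta)X_j]$, prime to $N$, with
\begin{equation}\label{cong}
\bar x_2+\cdots+\bar x_k\equiv(1+x_1)\bar x_1^2\pmod N.
\end{equation}
Put $H_1=Dx_1$, and $H_j=Dx_j/(j(j-1))$ for $j\geq2$. These are multiples of $k!$. For $j\geq2$ we have $1+3j\delta\le H_j/H_1\le1+(3j+2)\delta$, so that
\begin{equation*}
H_1<H_2<\cdots<H_k\le\Big(1+\frac1{2k}\Big)H_1.
\end{equation*}
Define integers
\begin{equation*}
a_1=D,\qquad a_{j+1}=a_j+\frac{H_{j+1}-H_j}j,\qquad b=H_1-\sum_ja_j.
\end{equation*}
The $a_j$ are strictly increasing and at most $D+H_1/(2k)$, so $b>0$ once $x_1>2k$. Now $h_1=H_1$, and the slopes of $h$ give $h_j=H_j$ for all $j$. Consequently
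\begin{equation*}
\rho=k\Big(1+x_1-x_1^2\sum_{j=2}^k\frac1{x_j}\Big).
\end{equation*}
By \eqref{cong} its numerator is divisible by $N$, and Lemma \ref{lrho} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thcurves}]
Let $N$ be the least multiple of $m$ that is large enough for Lemma \ref{lparam}, so that $N\ll_\epsilon m$. That lemma and Theorem \ref{thmain} give a curve $C$ of genus $g\ll_\epsilon m^\epsilon$, a map $t:C\to\mathbb{P}^1$ of degree $2k$, and a rational divisor class of order $N$. This proves the case $r=1$.

For general $r$, let $\Phi\in\Q(C)$ have divisor $N$ times a divisor in this class. The curve $\tilde C$ obtained by extracting an $N$-th root of $\Phi$ is a geometrically irreducible unramified cover of $C$. Compose $t$ with $r$ elements of $\mathrm{PGL}_2(\Q)$ so that the $r$ resulting maps have pairwise disjoint branch loci. Since $\mathbb{P}^1_{\Qbar}$ is simply connected, the fibre product $C'$ of these $r$ copies of $C$ is nonsingular and geometrically irreducible, and so is the fibre product of the $r$ copies of $\tilde C$. The $r$ pullbacks of $\Phi$ therefore generate $(\Z/N\Z)^r$ in $\Qbar(C')^*/\Qbar(C')^{*N}$. Hence the $r$ pullbacks of our divisor class generate $(\Z/N\Z)^r$ in $\Jac(C')(\Q)$. The curve $C'$ is $(2k)^r$-gonal, and by the Riemann--Hurwitz formula its genus is at most $r(2k)^{r-1}(g+2k)$.
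\end{proof}

We turn to number fields. For the rest of this section $k$, $N$, $b$ and the $a_j$ are as in Lemma \ref{lparam}, the integer $N$ is large in terms of $\epsilon$, and implied constants depend only on $\epsilon$ and $r$. Write an element of order $N$ in $G$ as $w/N$. Then
\begin{equation}\label{weq}
w\in\Z^k,\qquad Mw\equiv0\pmod N,\qquad\gcd(w_1,\ldots,w_k,N)=1.
\end{equation}

We use Weil's bound in the following form \cite[Th.\ 5.41]{LN}. If $\chi$ is a character of $\F_\ell^*$ of order $c>1$, and $f\in\F_\ell[z]$ has $D$ distinct roots and is not a constant times a $c$-th power, then $|\sum_{z\in\F_\ell}\chi(f(z))|\le(D-1)\sqrt\ell$. As in \cite{Lev,BiG}, the bad primes are handled by specializing close to one special fibre. Here it is the fibre $t=1$, on which every $\gamma_j$ equals $1$.

\begin{lemma}\label{lCM}
Let $\ell\equiv1\pmod{4N^3}$ be a prime, and let $E$ be a positive integer prime to $\ell$. There exist a totally real number $z$ of degree at most $2k$ and an element $\alpha\in\Q(\sqrt{-1},z)$ such that:
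\begin{enumerate}
\item[\rm(i)] $\alpha\bar\alpha=1$, where the bar denotes complex conjugation, and $(\alpha)$ is the $N$-th power of a fractional ideal;
\item[\rm(ii)] $\alpha\equiv1$ modulo every prime dividing $E$;
\item[\rm(iii)] modulo some prime above $\ell$, the element $\alpha$ reduces to an element of $\F_\ell^*$ that generates $\F_\ell^*/\F_\ell^{*N}$;
\item[\rm(iv)] $\log|d_{\Q(z)}|\ll N^\epsilon\log(\ell E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{A point modulo $\ell$.} Choose $t_0\in\F_\ell\setminus\{0,1\}$ such that $t_0^{2b}\neq-1$ and the $2k$ elements $jt_0^{\pm a_j}$ are distinct. This excludes only $O(h_1)$ values, and $\ell>N^3$. Modulo $N$-th powers, $\gamma^w(z,t_0)$ is a polynomial in $z$ whose roots are these $2k$ elements, with multiplicities congruent to $\pm w_j$ modulo $N$. By \eqref{weq}, Weil's bound applies to it for every nontrivial $\chi$ with $\chi^N=1$. So $\gamma^w(z,t_0)$ lies in any given class of $\F_\ell^*/\F_\ell^{*N}$ for at least $(\ell-2k)/N-2k\sqrt\ell>1$ values of $z$ other than the roots. We may therefore choose $z_0\in\F_\ell^*$ such that $F(z_0,t_0)\neq0$ and $\gamma^w(z_0,t_0)$ generates $\F_\ell^*/\F_\ell^{*N}$.

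\emph{The specialization.} Let $d$ be the least integer with $d>(4k+4)^k$ and $dF(z_0,t_0)=1$ in $\F_\ell$. Put $B=dE\,k!^{k+1}$, which is prime to $\ell$. Fix a prime $\mathfrak l$ of $\Qbar$ above $\ell$, and let $\iota\in\F_\ell$ be the reduction of $\sqrt{-1}$. Let $A$ be the least integer with
\begin{equation*}
A>2Bh_1d(2k)^k,\qquad A\equiv1\ (\mathrm{mod}\ B),\qquad A\equiv B\iota\,\frac{t_0+1}{t_0-1}\ (\mathrm{mod}\ \ell),
\end{equation*}
and let
\begin{equation*}
t=\frac{A+B\sqrt{-1}}{A-B\sqrt{-1}}.
\end{equation*}
Then $t\equiv t_0\pmod{\mathfrak l}$ and $\log A\ll\log(\ell E)$. As $\bar t=t^{-1}$, the polynomial
\begin{equation*}
f(Z)=d(t^b+t^{-b})\prod_{j=1}^k(Z-jt^{a_j})(Z-jt^{-a_j})-Z^k
\end{equation*}
has rational coefficients. They are integral at $\ell$, the leading one is a unit at $\ell$, and $f(z_0)=0$ in $\F_\ell$. So $f$ has a root $z\equiv z_0\pmod{\mathfrak l}$. We have $dF(z,t)=1$. We put $\alpha=\gamma^w(z,t)$, and (iii) holds.

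\emph{The real place.} The argument $\theta$ of $t$ satisfies $0<\theta\le2B/A$, so $h_1\theta<d^{-1}(2k)^{-k}$. For real $Z$,
\begin{equation*}
f(Z)=2d\cos(b\theta)\prod_{j=1}^k|Z-jt^{a_j}|^2-Z^k .
\end{equation*}
At $Z=1,\ldots,k$, the first term is at most $2d(kh_1\theta)^2(2k)^{2k-2}<1$, so $f(Z)<0$. At $Z=\frac12,\frac32,\ldots,k+\frac12$, the first term is at least $4^{-k}d>(k+1)^k$, so $f(Z)>0$. Thus $f$ has $2k$ distinct real roots, and $z$ is totally real. It follows that $\bar\gamma_j=\gamma_j^{-1}$, and so $\alpha\bar\alpha=1$. The polynomial $(A^2+B^2)^{h_1}f$ has integer coefficients of size $\exp(O(h_1\log A))$, and its discriminant is a nonzero multiple of $d_{\Q(z)}$. This gives (iv).

\emph{The finite places.} Let $v$ be the normalized valuation at a prime of $\Q(\sqrt{-1},z)$. If $v(B)=0$, then $N\mid v(\alpha)$ by Lemma \ref{lval} and \eqref{weq}. Suppose that $v(B)>0$. Then $v(t-1)\geq v(B)>k\,v(k!)$. We claim that $v(z-j)<v(j)+v(B)$ for every $j$. If this failed for some $j$, we would have $v(z)=v(j)\geq0$ and $v(z-jt^{a_j})\geq v(B)$. Equation \eqref{intro} would then give $k\,v(j)\geq v(B)$, which is false. By the claim, $(z-jt^{\pm a_j})/(z-j)$ reduces to $1$ at $v$. So does each $\gamma_j$, and so does $\alpha$. This proves (ii) and completes the proof of (i).
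\end{proof}

\begin{proof}[Proof of Theorem \ref{thfields}]
Let $n=2(2k)^r$, and let $\omega$ be the least common multiple of the orders of the roots of unity of degree at most $n$. Put $W=2\omega\,n!$. Let $N$ be the least sufficiently large multiple of $Wm$, so that $N\ll m$.

By Linnik's theorem \cite[Ch.\ 18]{IK}, the least prime congruent to $1$ modulo $Q$ is $Q^{O(1)}$. Taking $Q=4N^3\ell_1\cdots\ell_{i-1}$ for $i=1,\ldots,r$ in turn, we obtain distinct primes $\ell_i\equiv1\pmod{4N^3}$ with $\log\ell_i\ll\log N$. Let $z_i$ and $\alpha_i$ be given by Lemma \ref{lCM} with $\ell=\ell_i$ and $E=\prod_{j\neq i}\ell_j$. The field
\begin{equation*}
K=\Q(\sqrt{-1},z_1,\ldots,z_r)
\end{equation*}
is a CM field of degree at most $n$. The root discriminant of a compositum is at most the product of the root discriminants, so $\log|d_K|\ll m^\epsilon\log m$.

Write $(\alpha_i)=\mathfrak a_i^N$ in $K$, and consider the homomorphism
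\begin{equation*}
(\Z/N\Z)^r\to\Cl(K),\qquad(e_1,\ldots,e_r)\mapsto\prod_i[\mathfrak a_i]^{e_i}.
\end{equation*}
We show that $W$ kills its kernel. If $(e_i)$ is in the kernel, then $\prod_i\alpha_i^{e_i}=u\beta^N$ with $u$ a unit and $\beta\in K^*$. Dividing by the complex conjugate gives $\prod_i\alpha_i^{2e_i}=(u/\bar u)(\beta/\bar\beta)^N$. In a CM field $u/\bar u$ is a root of unity, so $\prod_i\alpha_i^{2\omega e_i}$ is an $N$-th power in $K$. Fix $i$, and reduce modulo a prime of $K$ lying over the prime in Lemma \ref{lCM}(iii). Let $c\le n$ be its residue degree. The $\alpha_j$ with $j\neq i$ reduce to $1$. Taking the norm to $\F_{\ell_i}$, we find that $N\mid2\omega ce_i$. Hence $N\mid We_i$.

The image of our homomorphism therefore surjects onto $(\Z/(N/W)\Z)^r$. Since $m\mid N/W$, we get $\rk_m\Cl(K)\geq r$. Replacing $\epsilon$ by $\epsilon/2$ removes the factor $\log m$.
\end{proof}

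\section{Applications and Examples}
\subsection{Counting fields uniformly in $m$}
As in \cite{Lev}, let $\cN_{m,n,r}(X)$ be the number of fields $K\subset\Qbar$ of degree $n$ with $\rk_m\Cl(K)\geq r$ and $|d_K|<X$. Theorem \ref{thfields} gives a lower bound in which $m$ may be as large as any fixed power of $\log X$.

\begin{corollary}
For all $A\geq1$ and $r\geq1$ there is an integer $n$ such that $\cN_{m,n,r}(X)\geq X^{1/(3n)}$ for all sufficiently large $X$ and all $m$ with $1<m\le(\log X)^A$.
\end{corollary}

\begin{proof}
Let $\epsilon=1/(2A)$ and $n=2\cdot n'(\epsilon,r)!$. Theorem \ref{thfields} gives a field $K$ with $\rk_{nm}\Cl(K)\geq r$ and $\log|d_K|\ll(\log X)^{1/2}$, for which $e=n/[K:\Q]$ is an integer greater than $1$. Let $q\le X^{1/(2n)}$ be a prime not dividing $nd_K$, and let $L=K(\sqrt[e]q)$. By Eisenstein's criterion $[L:\Q]=n$, and $|d_L|\le(|d_K|nq)^n<X$ for large $X$. The kernel of $\Cl(K)\to\Cl(L)$ is killed by $n$, so $\rk_m\Cl(L)\geq r$. Finally, $q$ is the only ramified prime of $L$ not dividing $nd_K$, so different $q$ give different fields.
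\end{proof}

\subsection{A family of $6$-gonal curves}
Take $k=3$ and $(a_1,a_2,a_3)=(1,2,3)$. Then
\begin{equation*}
M=\begin{pmatrix}b+7&1&1\\1&b+9&2\\1&2&b+12\end{pmatrix},\qquad\det M=b^3+28b^2+249b+711.
\end{equation*}
By Theorem \ref{thmain}, for every $b\geq1$ and all but finitely many $d\in\Q$, the equation
\begin{equation*}
d\,(t^b+t^{-b})\prod_{j=1}^3(z-jt^j)(z-jt^{-j})=z^3
\end{equation*}
defines a $6$-gonal curve of genus less than $12(b+6)$ whose Jacobian has a subgroup of $b^3+28b^2+249b+711$ rational points.

\subsection{Hyperelliptic Jacobians of large $4$-rank}
We now prove Theorem \ref{thfour}. The argument imitates R\'edei's criterion for the $4$-rank of a quadratic field. We construct polynomials that are all squares modulo one another, with norms taking the place of Dirichlet's theorem and quadratic reciprocity.

\begin{lemma}\label{lsq}
There are pairwise coprime squarefree polynomials $f_0=-x,f_1,f_2,\ldots$ in $\Q[x]$ such that $f_i$ is monic of positive even degree for $i\geq1$, and $f_i$ is a square modulo $f_j$ whenever $i\neq j$.
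\end{lemma}

\begin{proof}
Given $f_0,\ldots,f_{i-1}$, choose an integer $e$ larger than their degrees, and let
\begin{equation*}
P(x,c)=\prod\Big(x^e+c\pm\sqrt{f_0}\pm\cdots\pm\sqrt{f_{i-1}}\Big)\in\Q[x,c],
\end{equation*}
the product being over all $2^i$ choices of sign. As a polynomial in $c$ it is monic with distinct roots, because the $\sqrt{f_j}$ are linearly independent over $\Q(x)$. So $P$ is squarefree and has no nonconstant factor in $\Q[x]$. It is also monic in $x$, of degree $2^ie$. Hence for all but finitely many $c\in\Q$, the polynomial $f_i=P(x,c)$ is squarefree and prime to $f_0\cdots f_{i-1}$.

Let $j<i$. Modulo $f_j$, the polynomial $f_i$ is the square of the analogous product with $\sqrt{f_j}$ omitted. Conversely, let $\xi$ be a root of $f_i$. The root is simple and each $\sqrt{f_j}$ is holomorphic near $\xi$, so exactly one factor of the product vanishes there. Thus there is a unique tuple $(y_0,\ldots,y_{i-1})$ with $y_j^2=f_j(\xi)$ and $\xi^e+c+\sum_jy_j=0$. By uniqueness, $y_j\in\Q(\xi)$. So $f_j$ is a square modulo $f_i$.
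\end{proof}

\begin{proof}[Proof of Theorem \ref{thfour}]
We recall the standard $2$-descent \cite{Sch,Sto}. Let $f\in\Q[x]$ be monic and squarefree of odd degree, let $J$ be the Jacobian of $y^2=f(x)$, and let $L=\Q[x]/(f)$. There is an injective homomorphism $J(\Q)/2J(\Q)\to L^*/L^{*2}$. If $f=UV$ with $U$ monic of even degree, it sends the $2$-torsion point
\begin{equation*}
T_U=\Big[\sum_{U(\xi)=0}\big((\xi,0)-\infty\big)\Big]
\end{equation*}
to the class of $U-V$.

We may assume that $r\geq2$. Take $f=xf_1\cdots f_r$, with the $f_i$ from Lemma \ref{lsq}, and $U=f_i$ with $1\le i\le r$. Modulo $V$ we have $U-V\equiv f_i$, which is a square. Modulo $U$ we have $U-V\equiv\prod_{0\le j\le r,\,j\neq i}f_j$, which is also a square. So $T_{f_i}\in2J(\Q)$. The points $T_{f_1},\ldots,T_{f_r}$ are independent in $J[2]$, so rational halves of them generate a subgroup $(\Z/4\Z)^r$. The point at infinity is a rational Weierstrass point.
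\end{proof}

\end{document}
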